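\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bX}{\boldsymbol{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\title{Almost all one-vertex complete square complexes are irreducible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that almost every one-vertex complete square complex with $m$ horizontal and $n$ vertical edges defines an irreducible, hereditarily just-infinite lattice in a product of two trees, provided that $m$ and $n$ are large and each is subexponential in the other. In the same range, we show that these lattices fall into $((4e^{-3}+o(1))mn)^{mn}$ commensurability classes. This answers the torsion-free case of a counting problem of Caprace, with a sharp constant.
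\end{abstract}

\section{Introduction}

The first finitely presented torsion-free simple groups were constructed by Burger and Mozes~\cite{BM00b}. Their examples, like the non-residually finite groups of Wise~\cite{Wis07}, come from a very elementary kind of object: a set of squares with labelled sides, in which every possible corner appears exactly once.

To make this precise, let $A^+=\{a_1,\dots,a_m\}$ and $B^+=\{b_1,\dots,b_n\}$ be sets of \emph{horizontal} and \emph{vertical} generators. Let $A$ and $B$ be the corresponding sets of \emph{letters}, that is, of generators and their inverses. A \emph{square} is a set of four words
\begin{equation}\label{eq:square}
aba'b',\qquad a'b'ab,\qquad a^{-1}b'^{-1}a'^{-1}b^{-1},\qquad a'^{-1}b^{-1}a^{-1}b'^{-1},
\end{equation}
where $a,a'\in A$, $b,b'\in B$ and $(a,b)\ne(a',b')$. Its \emph{corners} are the four distinct pairs $(a,b)$, $(a',b')$, $(a^{-1},b'^{-1})$ and $(a'^{-1},b^{-1})$ with which these words begin. A \emph{one-vertex complete square complex}, or \emph{$(m,n)$-complex}, is a set $X$ of $mn$ squares such that each pair in $A\times B$ is a corner of exactly one of them. Let $\Gamma_X$ be the group with generators $A^+\cup B^+$ and with the words of these squares as relators.

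The group $\Gamma_X$ acts simply transitively on the vertices of the product $T_{2m}\times T_{2n}$ of two regular trees. Subgroups of $\Aut(T_{2m})\times\Aut(T_{2n})$ with this property are called \emph{BMW groups} of degree $(2m,2n)$, and the groups $\Gamma_X$ are precisely the torsion-free ones (see \cite[Section~4]{Cap19}). For example, if every square is a commutator then $\Gamma_X$ is a direct product of two free groups. We say that $X$ and $\Gamma_X$ are \emph{irreducible} if no finite-index subgroup of $\Gamma_X$ is such a product. An infinite group is \emph{just-infinite} if its proper quotients are all finite, and \emph{hereditarily just-infinite} if all its finite-index subgroups are just-infinite. Finally, let $\Gamma_X^+$ be the index-4 subgroup represented by the words with an even number of letters from each of $A$ and $B$.

It is natural to ask whether irreducible complexes are the rule or the exception. Small cases were enumerated by Kimberley and Robertson~\cite{KR02} and studied extensively by Rattaggi~\cite{Rat04}, and Stix and Vdovina~\cite{SV17} gave a mass formula. Pr\'evost~\cite{Pre18} presented evidence that a generic complete square complex contains an \emph{anti-torus}, a configuration which forces irreducibility. Caprace~\cite[Problem~4.26]{Cap19} asked for the asymptotic number of commensurability classes of BMW groups of large degree. (Two groups are \emph{commensurable} if they have isomorphic finite-index subgroups.)

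The closest earlier work is due to Lazarovich, Levcovitz and Margolis~\cite{LLM23}. They showed that the number of commensurability classes in degree $(d_1,d_2)$ lies between $(d_1d_2)^{\alpha d_1d_2}$ and $(d_1d_2)^{\alpha' d_1d_2}$ for some constants $0<\alpha<\alpha'$. They also introduced a random model in which, for $d_2>d_1^5$, the group is irreducible and hereditarily just-infinite with high probability. Their lower bound and their random model both use groups generated by involutions, so neither applies to the groups $\Gamma_X$. They conjectured that almost all BMW groups are virtually simple. The torsion-free counterpart of their conjecture is as follows.

\begin{conjecture}\label{conj:simple}
As $m,n\to\infty$, the group $\Gamma_X$ is virtually simple for almost every $(m,n)$-complex $X$.
\end{conjecture}

Involutions allow relators that occupy only one or two corners, and with such relators one can build a presentation out of independently chosen permutations. Without torsion, every relator occupies four corners. A complex is then a perfect matching in a sparse 4-uniform hypergraph, and a uniformly random complex is as awkward to handle as a uniformly random Latin square.

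In this paper we prove that almost all complexes are irreducible, and that their groups are close to simple in two different senses. We write $\mu=\min(m,n)$, and assume throughout that
\begin{equation}\label{eq:range}
m,n\to\infty\qquad\text{and}\qquad\log(m+n)=o(\mu).
\end{equation}
This includes the case $m=n$, and every range in which $m$ and $n$ are polynomially related.

\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that the following holds. If $\bX$ is a uniformly random $(m,n)$-complex, then with probability $1-o(1)$:
\begin{enumerate}
\item $\Gamma_{\bX}$ is irreducible and hereditarily just-infinite;
\item $\Gamma_{\bX}^+$ is perfect, and has no nontrivial quotient of order at most $e^{c\mu}$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} falls short of Conjecture~\ref{conj:simple}, because it does not exclude very large finite quotients. However, it is enough to solve the torsion-free case of Caprace's problem in the range~\eqref{eq:range}.

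\begin{thm}\label{thm:count}
The number of commensurability classes of torsion-free BMW groups of degree $(2m,2n)$ is
\[
\left((1+o(1))\frac{4mn}{e^3}\right)^{mn}.
\]
The same estimate holds if we only count groups $\Gamma_X$ for which $\Gamma_X^+$ is simple.
\end{thm}

Our proofs use methods from the study of random designs. We first estimate the number of complexes up to a factor $e^{o(mn)}$. Events which constrain a positive fraction of the squares can then be excluded by counting, an approach which goes back to Babai's work on Steiner triple systems~\cite{Bab80}. This cannot detect events involving only a few generators. For these we use a switching argument, in the spirit of McKay and Wanless~\cite{MW99}, after viewing a complex as an edge-colouring of a bipartite multigraph.

\subsection{Structure of the paper}

Section~\ref{sec:counting} contains the counting estimates. In Section~\ref{sec:sufficient} we state three key lemmas and deduce Theorem~\ref{thm:main} from them. The lemmas are proved in Sections~\ref{sec:expansion}, \ref{sec:local} and~\ref{sec:solutions}. Theorem~\ref{thm:count} is proved in Section~\ref{sec:comm}, and Section~\ref{sec:concluding} lists some open questions.

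\subsection{Notation}

Asymptotic notation refers to the limit~\eqref{eq:range}, and ``a.a.s.'' means ``with probability $1-o(1)$''. We often use the fact that $(m+n)\log(m+n)=o(mn)$. Logarithms are natural unless a base is shown. We write $N(m,n)$ for the number of $(m,n)$-complexes, and $\bX$ for a uniformly random one.

A \emph{word of $X$} is a word of one of its squares. So for each $(a,b)\in A\times B$ there is exactly one word of $X$ beginning with $ab$. The square~\eqref{eq:square} has two vertical \emph{sides}, which carry the generators underlying $b$ and $b'$, and likewise two horizontal sides. In a complex, each vertical generator is carried by $2m$ sides and each horizontal generator by $2n$ sides. Our definitions and~\eqref{eq:range} are symmetric in $A$ and $B$, so each statement about vertical generators has a horizontal counterpart.

\section{Counting complexes}\label{sec:counting}

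In this section we prove that
\begin{equation}\label{eq:N}
N(m,n)=\left(4mn/e^3\right)^{mn}e^{o(mn)},
\end{equation}
and give two ways to show that a family of complexes is much smaller than this.

\subsection{Complexes as edge-colourings}\label{subsec:colour}

A \emph{listing} of a complex is obtained by ordering its squares and choosing one word from each. Every complex has exactly $(mn)!\,4^{mn}$ listings.

Consider any sequence of $mn$ words $aba'b'$ with $a,a'\in A$ and $b,b'\in B$. We associate with it a bipartite multigraph on $A\times\{+,-\}$, with edges coloured by $B^+$. If $b=y^{s}$ and $b'=y'^{s'}$, where $y,y'\in B^+$ and $s,s'\in\{+,-\}$, then the word $aba'b'$ contributes
\begin{itemize}
\item an edge of colour $y$ between $(a,s)$ and $(a'^{-1},-s)$, and
\item an edge of colour $y'$ between $(a',s')$ and $(a^{-1},-s')$.
\end{itemize}
These two edges represent the vertical sides, and we call them \emph{partners}. An occurrence of the corner $(x,y^s)$ is the same thing as an edge of colour $y$ at the vertex $(x,s)$. Hence the sequence is a listing of a complex if and only if the colouring is proper. In that case each colour $y$ forms a perfect matching $M_y$ with $2m$ edges.

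The uncoloured multigraph depends only on the horizontal letters and the signs. Therefore, \emph{any proper recolouring of the multigraph of a listing gives another listing}.

The theorem of Egorychev and Falikman~\cite{Ego81,Fal81} says that a doubly stochastic $k\times k$ matrix has permanent at least $k!/k^k\ge e^{-k}$. It has the following immediate consequence.

\begin{thm}\label{thm:vdW}
A $j$-regular bipartite multigraph with parts of size $2m$ has at least $(j/e)^{2m}$ perfect matchings. Hence it has at least $(j!/e^j)^{2m}$ proper edge-colourings with $j$ given colours.
\end{thm}

\begin{proof}[Proof of the lower bound in~\eqref{eq:N}]
Adding a vertical generator which commutes with all of $A$ shows that $N(m,n)\ge N(m,n-1)$. So, at the cost of a factor $(mn)^{O(m)}=e^{o(mn)}$, we may assume that $8\mid n$.

We count listings. First choose the signs so that each of the four patterns $(s,s')$ occurs in $mn/4$ words. Then choose the horizontal letters so that, among the words with a given pattern, each letter of $A$ occurs $n/8$ times in the first position and $n/8$ times in the third. Of the $k^L$ sequences of length $L$ over $k$ symbols, at least $k^L/(L+1)^k$ use all symbols equally often, provided $k\mid L$. So we have at least $(16m^2)^{mn}(mn)^{-O(m)}$ choices.

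Each sign pattern contributes $n/4$ to every degree, so the resulting multigraph is $n$-regular. By Theorem~\ref{thm:vdW} it has at least $(n/e^2)^{2mn}$ proper colourings. Dividing by $(mn)!\,4^{mn}$ and using Stirling's formula gives the bound.
\end{proof}

\subsection{An entropy bound}

The case $\delta=1$ of the next lemma is the upper bound in~\eqref{eq:N}. The proof is the entropy argument of Radhakrishnan~\cite{Rad97}, in the form developed for designs by Linial and Luria~\cite{LL13,Lur17}.

\begin{lem}\label{lem:entropy}
Fix $0<\delta\le1$. Let $\F$ be a family of squares such that each corner belongs to at most $d=4\delta mn$ of them. Then at most $(d/e^3)^{mn}e^{o(mn)}$ complexes are contained in $\F$, where the error term is uniform in $\F$. Consequently $\Pr(\bX\subseteq\F)\le\delta^{mn}e^{o(mn)}$.
\end{lem}

\begin{proof}
Fix a complex $X$ and a corner $v=(a,b)$. Call a square $aba'b'$ \emph{exceptional} if two of its corners lie in the same square of $X$. Its corners $v$, $(a^{-1},b'^{-1})$, $(a'^{-1},b^{-1})$, $(a',b')$ depend on neither of $a',b'$, on $b'$ only, on $a'$ only, and on both, respectively. So for each of the six pairs of corners, the requirement that they lie in the same square of $X$ leaves at most three choices for one of $a',b'$ once the other is given. Thus there are at most $K=O(m+n)$ exceptional squares at $v$.

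Now let $\boldsymbol Y$ be uniform among the complexes contained in $\F$. Give the corners independent uniform labels in $[0,1]$. Go through the corners in decreasing order of label, revealing the square of $\boldsymbol Y$ at each. Let $\boldsymbol n_v=1$ if $v$ is already covered when we reach it. Otherwise, let $\boldsymbol n_v$ be the number of squares of $\F$ at $v$ that share no corner with a revealed square. By the chain rule, the entropy of $\boldsymbol Y$ is at most $\sum_v\mathbb E\log\boldsymbol n_v$.

Condition on $\boldsymbol Y$ and on the label $\tau$ of $v$. The corner $v$ is reached uncovered with probability $\tau^3$. Given this, each non-exceptional square at $v$ is still available with probability $\tau^{12}$. By Jensen's inequality, and since $K=o(d)$,
\[
\mathbb E\log\boldsymbol n_v\le\int_0^1\tau^3\log(K+d\tau^{12})\,d\tau=\frac14\int_0^1\log(K+du^3)\,du=\frac{\log d-3+o(1)}4.
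\]
Summing over the $4mn$ corners proves the first assertion. The second follows from the lower bound in~\eqref{eq:N}.
\end{proof}

\subsection{Predictable steps}

Fix an ordering of $A\times B$. We can \emph{expose} a complex in $mn$ steps: at each step, take the first corner $(a,b)$ not yet covered, and reveal the pair $(a',b')$ for which $aba'b'$ is a word of the complex. A \emph{prediction rule of size $k$} names, before each step, a set of at most $k$ pairs, depending only on what has been revealed. The step is \emph{predicted} if the revealed pair belongs to this set.

\begin{lem}\label{lem:predict}
Fix $\rho>0$, and consider $e^{O(mn)}$ prediction rules, all of size $k=o(mn)$. A.a.s.\ none of them predicts $\rho mn$ or more steps in the exposure of $\bX$.
\end{lem}

\begin{proof}
For a given rule, specify $\lceil\rho mn\rceil$ predicted steps and then the outcome of every step. This shows that at most $2^{mn}(k/4mn)^{\rho mn}(4mn)^{mn}$ complexes have that many predicted steps. By~\eqref{eq:N}, this is an $e^{-\omega(mn)}$-fraction of all complexes.
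\end{proof}

\section{Sufficient properties}\label{sec:sufficient}

We now describe three properties of a complex which together imply the conclusions of Theorem~\ref{thm:main}. Fix
\[
\beta=10^{-3},\qquad\eps=10^{-5},\qquad c=\eps/40.
\]

The first property says that no small set of generators comes close to spanning a subcomplex.

\begin{defn}
A square \emph{leaves} a set $S\subseteq B^+$ if exactly one of its vertical sides carries a generator in $S$. A complex is \emph{vertically expanding} if every $S\subseteq B^+$ with $|S|\le\eps n$ is left by at least $\beta m|S|$ of its squares. It is \emph{expanding} if it is both vertically and horizontally expanding.
\end{defn}

\begin{lem}\label{lem:expanding}
A.a.s.\ $\bX$ is expanding.
\end{lem}

The second property concerns the way in which vertex stabilisers act on the two trees.

\begin{defn}
For a word $aba'b'$ of $X$, put $\sigma_a(b)=b'^{-1}$. By~\eqref{eq:square}, each $\sigma_a$ is a permutation of $B$, with inverse $\sigma_{a^{-1}}$. The \emph{vertical local group} $P_B\le\Sym(B)$ is the group generated by the $\sigma_a$. The horizontal local group $P_A\le\Sym(A)$ is defined symmetrically.
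\end{defn}

The stabiliser in $\Gamma_X$ of the base vertex of $T_{2n}$ is generated by $A$, and $P_B$ is the permutation group that it induces on the edges at this vertex. The importance of the local groups comes from the following theorem. Part~1 is a special case of Caprace's irreducibility criterion~\cite{Cap22}. Part~2 is due to Burger and Mozes (\cite[Propositions~3.3.1 and~3.3.2]{BM00a} and \cite[Theorem~4.1]{BM00b}).

\begin{thm}\label{thm:criterion}
Let $\Gamma$ be a BMW group with degrees $d_1\ge d_2\ge7$, whose local groups contain $\Alt(d_1)$ and $\Alt(d_2)$.
\begin{enumerate}
\item If $d_1<d_2!/2-1$, then $\Gamma$ is irreducible.
\item If $\Gamma$ is irreducible, then it is hereditarily just-infinite.
\end{enumerate}
\end{thm}

Under~\eqref{eq:range}, the conditions on the degrees hold for all sufficiently large $m$ and $n$.

\begin{lem}\label{lem:local}
A.a.s.\ the local groups of $\bX$ contain $\Alt(A)$ and $\Alt(B)$.
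\end{lem}

The third property is a combinatorial way to express the absence of quotients.

\begin{defn}
A \emph{solution} of $X$ in a group $H$ consists of functions $f_1,f_3\colon A\to H$ and $f_2,f_4\colon B\to H$ such that
\begin{equation}\label{eq:solution}
f_1(a)f_2(b)f_3(a')f_4(b')=1
\end{equation}
for every word $aba'b'$ of $X$. It is \emph{constant} if all four functions are constant.
\end{defn}

\begin{lem}\label{lem:solutions}
A.a.s.\ every solution of $\bX$ in an abelian group, or in a simple group of order at most $e^{c\mu}$, is constant.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~1 follows from Lemma~\ref{lem:local} and Theorem~\ref{thm:criterion}.

For part~2, every nontrivial finite group has a simple quotient. So it suffices to show that every homomorphism $\phi\colon\Gamma_{\bX}^+\to H$ is trivial, when $H$ is as in Lemma~\ref{lem:solutions}. Using the coset representatives $1,a_1,a_1b_1,b_1$, define
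\[
f_1(a)=\phi(aa_1^{-1}),\quad f_2(b)=\phi(a_1bb_1^{-1}a_1^{-1}),\quad f_3(a)=\phi(a_1b_1ab_1^{-1}),\quad f_4(b)=\phi(b_1b).
\]
The product in~\eqref{eq:solution} telescopes to $\phi(aba'b')=1$. So these functions form a solution, which must be constant. Since $f_1(a_1)=f_2(b_1)=f_4(b_1^{-1})=1$, the functions $f_1,f_2,f_4$ are identically $1$, and then so is $f_3$. The arguments of $\phi$ above are, up to inversion, all the Schreier generators of $\Gamma_{\bX}^+$. Hence $\phi$ is trivial.
\end{proof}

\section{Expansion via recolouring}\label{sec:expansion}

In this section we prove Lemma~\ref{lem:expanding}. The idea is to mix each colour of a non-expanding set with two other colours. This can be done in exponentially many ways. On the other hand, the original colouring can almost be recovered from the result, because the edges of the non-expanding set are recognisable from their partners.

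We first need two crude properties. Call an ordered pair $(y,z)$ of distinct colours \emph{tame} if $M_y\cup M_z$ has at most $\eps m$ cycles, counting two parallel edges as a cycle.

\begin{lem}\label{lem:typical}
A.a.s.\ $\bX$ has the following properties.
\begin{enumerate}
\item At most $\eps mn$ squares carry the same generator on both vertical sides.
\item At most $\eps n^2$ ordered pairs of distinct colours are not tame.
\end{enumerate}
\end{lem}

\begin{proof}
For the first property, apply Lemma~\ref{lem:predict} to the rule of size $4m$ which predicts that $b'\in\{b,b^{-1}\}$.

If the second property fails, we can greedily find at least $\eps n/4$ disjoint pairs of colours that are not tame. There are $n^{O(n)}=e^{o(mn)}$ families of disjoint pairs. For each such family, consider the rule which predicts that the next square completes a cycle in $M_y\cup M_z$, for some pair $(y,z)$ in the family.

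We claim that this rule has size at most $4n+8m$. Suppose the completed cycle contains just one of the two new edges. Given $(a,b)$ and $b'$, we know the colour of this edge and one of its ends. Its other end must be the far end of the alternating path which has already been revealed, and this determines $a'$. So this case accounts for at most $2\cdot2n$ pairs $(a',b')$. If the cycle contains both new edges, then there are at most four choices for $b'$, giving at most $8m$ pairs. This proves the claim.

Each step completes at most two of the relevant cycles. So if the second property fails, one of our rules predicts at least $\eps^2mn/8$ steps. By Lemma~\ref{lem:predict}, this a.a.s.\ does not happen.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expanding}]
By symmetry, it suffices to consider vertical expansion. Let $\mathcal L$ be the set of all listings of $(m,n)$-complexes. For $1\le k\le\eps n$, let $\mathcal L_k\subseteq\mathcal L$ consist of the listings which have both properties in Lemma~\ref{lem:typical}, and in which some $k$-set $S\subseteq B^+$ is left by fewer than $\beta mk$ squares. We will show that
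\begin{equation}\label{eq:switch}
|\mathcal L_k|\le\left(n^3e^{-m/10}\right)^k|\mathcal L|.
\end{equation}
Since $\log n=o(m)$, the lemma then follows by summing over $k$.

\emph{Choosing auxiliary colours.} Take $L\in\mathcal L_k$, and fix a corresponding set $S=\{x_1,\dots,x_k\}$. We claim that there are disjoint tame pairs $(y_1,z_1),\dots,(y_k,z_k)$, avoiding $S$, whose union $T$ has the following property:
\begin{equation}\label{eq:T}
\text{at most $\beta mk$ edges have both their own colour and their partner's colour in $T$.}
\end{equation}
To see this, choose the pairs one at a time, each uniformly among the tame pairs avoiding $S$ and the earlier choices. There are always at least $n^2/2$ options. So, conditionally on the past, a given colour is used at a given step with probability at most $4/n$, and two given colours are used together with probability at most $4/n^2$. Therefore a given colour lies in $T$ with probability at most $4k/n$, and two given distinct colours both lie in $T$ with probability at most $20k^2/n^2$. At most $2\eps mn$ edges have the same colour as their partner. So the expected number of edges counted in~\eqref{eq:T} is at most
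\[
2\eps mn\cdot\frac{4k}n+2mn\cdot\frac{20k^2}{n^2}\le48\eps mk\le\beta mk.
\]
This proves the claim. Fix one such choice of pairs for each $L$.

\emph{Recolouring.} Let $G_i$ be the cubic multigraph $M_{x_i}\cup M_{y_i}\cup M_{z_i}$. For each $i$, recolour $G_i$ properly with the colours $x_i,y_i,z_i$. Every perfect matching of $G_i$ extends to such a colouring. By Theorem~\ref{thm:vdW}, we obtain at least $(3/e)^{2mk}$ different listings $L'\in\mathcal L$ from $L$.

\emph{Recovering $L$.} Now fix $L'$. We bound the number of $L\in\mathcal L_k$ that can give rise to it. There are at most $n^{3k}$ choices for the triples $(x_i,y_i,z_i)$. These determine the edge sets $G_i$, whose union $G$ has $6mk$ edges. They also determine the set $I$ of edges of $G$ whose partner is in $G$.

Let $E$ be the set of edges whose colour in $L$ belongs to $S$. An edge of $E\setminus I$ comes from a square leaving $S$. An edge of $I\setminus E$ either comes from a square leaving $S$, or is counted in~\eqref{eq:T}. Hence $|E\mathbin{\triangle}I|\le3\beta mk$, and the number of possibilities for $E$ is at most
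\[
\sum_{j\le3\beta mk}\binom{6mk}j\le(2e/\beta)^{3\beta mk}\le e^{0.03mk}.
\]
Given $E$, the matching $M_{x_i}$ of $L$ is $E\cap G_i$. The rest of $G_i$ is a union of at most $\eps m$ cycles, so it has at most $2^{\eps m}$ proper colourings with $y_i$ and $z_i$. These choices determine $L$.

Counting the pairs $(L,L')$ in two ways, we get
\[
|\mathcal L_k|(3/e)^{2mk}\le|\mathcal L|\,n^{3k}e^{0.03mk}2^{\eps mk}.
\]
Since $2\log(3/e)>0.19$, this implies~\eqref{eq:switch}.
\end{proof}

\section{The local groups}\label{sec:local}

In this section we prove Lemma~\ref{lem:local}. By symmetry we only need to consider $P_B$. We show in turn that a.a.s.\ it preserves no nontrivial partition into equal blocks, that it is transitive, and that it is not a small primitive group.

\subsection{Invariant partitions}\label{subsec:blocks}

Suppose that $P_B$ permutes the blocks of a partition of $B$ into $\ell$ blocks of size $s=2n/\ell$, where $2\le\ell\le n$. We do not assume that $P_B$ is transitive. There are at most $(2n)^{2n}=e^{o(mn)}$ partitions of $B$.

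First suppose that $\ell\le\sqrt n$. Fix the partition, and the permutations of the blocks induced by $\sigma_{a_1},\dots,\sigma_{a_m}$. There are at most $\ell!^m=e^{o(mn)}$ choices for the latter. In any word $aba'b'$ of the complex, the block containing $b'^{-1}$ is now determined by $(a,b)$. So each corner belongs to at most $2ms\le2mn$ of the squares compatible with our choices. By Lemma~\ref{lem:entropy} and the union bound, this case has probability at most $2^{-mn}e^{o(mn)}$.

Next suppose that $\ell>\sqrt n$, and fix the partition. The action on the blocks is described by $m\ell\le mn$ \emph{entries}, namely the images of the blocks under $\sigma_{a_1},\dots,\sigma_{a_m}$. A word $aba'b'$ tells us that $\sigma_a(b)=b'^{-1}$ and $\sigma_{a'}(b')=b^{-1}$. Each of these equations specifies one entry.

Consider the rule which predicts that $a'\in\{a,a^{-1}\}$, or that one of the two equations repeats an entry specified at an earlier step. Given $(a,b)$ and $a'$, each equation can repeat an entry for at most $s$ values of $b'$. So the rule has size at most $4n+4ms\le4n+8m\sqrt n=o(mn)$. Every step that is not predicted specifies two new entries, so at least $mn/2$ steps are predicted. By Lemma~\ref{lem:predict}, this a.a.s.\ happens for none of the partitions.

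\subsection{Transitivity}

By~\eqref{eq:square}, if $\sigma_a(b)=b'^{-1}$ for a word $aba'b'$, then $\sigma_{a'^{-1}}(b^{-1})=b'$. So inversion permutes the orbits of $P_B$. Suppose that there is an orbit $O\ne B$. If $O\cup O^{-1}=B$, then $\{O,O^{-1}\}$ is an invariant partition into two equal blocks, which we have already excluded.

Otherwise, either $O\cup O^{-1}$ or its complement corresponds to a set $S\subseteq B^+$ with $1\le|S|\le n/2$ that is left by no square. Lemma~\ref{lem:expanding} a.a.s.\ excludes this for $|S|\le\eps n$. For a fixed $S$ with $\eps n<|S|\le n/2$, each corner belongs to at most $4(1-\eps)mn$ squares that do not leave $S$. By Lemma~\ref{lem:entropy}, the probability that there is such a set is at most $2^n(1-\eps)^{mn}e^{o(mn)}=o(1)$.

\subsection{Small primitive groups}

We now know that $P_B$ is a.a.s.\ primitive. We use two facts about a primitive group $P$ of degree $k\ge4$. Praeger and Saxl~\cite{PS80} proved that $|P|\le4^k$ unless $P$ contains $\Alt(k)$. Holt and Roney-Dougal~\cite{HR13} proved that $P$ can be generated by at most $\log_2k$ elements.

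Thus, if $P_B$ is primitive and does not contain $\Alt(B)$, there are at most $(2n)!^{\log_2(2n)}$ choices for $P_B$, and then at most $4^{2mn}$ choices for $\sigma_{a_1},\dots,\sigma_{a_m}$. Given these permutations, each step of the exposure has at most $2m$ outcomes. The number of such complexes is therefore at most
\[
e^{O(n\log^2n)}(32m)^{mn}=\left(mn^{o(1)}\right)^{mn},
\]
where we used $\log n=o(m)$. This is $o(N(m,n))$ by~\eqref{eq:N}, which completes the proof of Lemma~\ref{lem:local}.

\section{Solutions in groups}\label{sec:solutions}

In this section we prove Lemma~\ref{lem:solutions}. Say that a quadruple $f=(f_1,f_2,f_3,f_4)$ is \emph{nearly constant} if each $f_i$ takes a single value on at least a $(1-\eps/4)$-fraction of its domain. Expansion takes care of nearly constant solutions, and counting takes care of the rest.

\begin{lem}\label{lem:nearly}
Every nearly constant solution of an expanding complex, in any group, is constant.
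\end{lem}

\begin{proof}
Let $\gamma_i$ be the most common value of $f_i$. Let $S_A$ be the set of $x\in A^+$ such that $f_i(x^{s})\ne\gamma_i$ for some $i\in\{1,3\}$ and some sign $s$. Define $S_B\subseteq B^+$ in the same way, with $i\in\{2,4\}$. Then $|S_A|\le\eps m$ and $|S_B|\le\eps n$. At most $2n|S_A|+2m|S_B|<mn$ squares have a side in $S_A\cup S_B$. Applying~\eqref{eq:solution} to any other square gives $\gamma_1\gamma_2\gamma_3\gamma_4=1$.

Suppose that $S_B\ne\emptyset$. A square with a side in $S_A$ and a side in $S_B$ has a corner formed from these two generators. So there are at most $4|S_A||S_B|<\beta m|S_B|$ such squares. By expansion, some square leaves $S_B$ and has no side in $S_A$. Let $y\in S_B$ be the generator on one of its sides, so that the other three sides lie outside $S_A\cup S_B$.

As we run through the four words~\eqref{eq:square} of this square, the side carrying $y$ appears in the second and in the fourth position, each with both signs. In each of the resulting equations~\eqref{eq:solution}, the other three factors take their most common values. Hence $f_2(y^{\pm1})=\gamma_2$ and $f_4(y^{\pm1})=\gamma_4$, contradicting $y\in S_B$. So $S_B=\emptyset$, and symmetrically $S_A=\emptyset$.
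\end{proof}

\begin{lem}\label{lem:fixed}
Fix a group $H$ and a quadruple $f$ with values in $H$ that is not nearly constant. Then $f$ is a solution of $\bX$ with probability at most $e^{-\eps mn/4+o(mn)}$, uniformly in $H$ and $f$.
\end{lem}

\begin{proof}
Let $\F$ be the family of squares all of whose words satisfy~\eqref{eq:solution}, and fix a corner $(a,b)$. For a square $aba'b'$ in $\F$, the letter $b'$ determines $f_3(a')$. Using the word $a'b'ab$, it also determines $f_1(a')$. Similarly, $a'$ determines $f_2(b')$ and $f_4(b')$.

One of the four functions takes every value on less than a $(1-\eps/4)$-fraction of its domain. So at most $4(1-\eps/4)mn$ squares of $\F$ contain $(a,b)$, and we may apply Lemma~\ref{lem:entropy}.
\end{proof}

There are infinitely many abelian groups, so we cannot take a union bound over all of them. Instead we bound the number of possible systems of linear equations. A related idea was used for random groups by Kozma and Lubotzky~\cite{KL19}.

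\begin{proof}[Proof of Lemma~\ref{lem:solutions}]
By Lemmas~\ref{lem:expanding} and~\ref{lem:nearly}, it suffices to show that a.a.s.\ all the solutions in question are nearly constant.

There are at most two finite simple groups of any given order (see~\cite{KLST90}). So the number of pairs $(H,f)$, with $H$ simple of order at most $e^{c\mu}$, is at most
\[
2e^{c\mu}\cdot e^{4c\mu(m+n)}\le e^{8cmn+o(mn)}.
\]
Since $8c<\eps/4$, Lemma~\ref{lem:fixed} and the union bound deal with these groups.

For abelian groups, let $\Lambda=\Z^{4(m+n)}$ have a basis consisting of formal symbols $f_i(x)$. Each word $aba'b'$ gives a vector $f_1(a)+f_2(b)+f_3(a')+f_4(b')$ of Euclidean length~$2$. Let $\Lambda_X$ be the subgroup generated by the vectors of the words of $X$. The images of the basis vectors form a solution of $X$ in $\Lambda/\Lambda_X$, and every abelian solution is a homomorphic image of this one. So we only need to consider this solution.

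Let $r\le4(m+n)$ be the rank of $\Lambda_X$, and choose $r$ linearly independent vectors among its generators. The index in $\Lambda_X$ of the subgroup that they span divides each of their $r\times r$ minors. By Hadamard's inequality, this index is at most $2^r$. Adding a generator from outside the current subgroup at least halves the index. Hence $\Lambda_X$ is generated by the vectors of at most $2r$ words.

There are at most $(4mn)^2$ words in total. So, as $X$ varies, there are only $(mn)^{O(m+n)}=e^{o(mn)}$ possibilities for $\Lambda_X$. Lemma~\ref{lem:fixed} and the union bound complete the proof.
\end{proof}

\section{Commensurability classes}\label{sec:comm}

In this section we prove Theorem~\ref{thm:count}. The upper bound is immediate from~\eqref{eq:N}. For the lower bound we follow the strategy of \cite{BM00b,LLM23}: we combine a variable complex with a fixed one whose group has almost no finite quotients. The sharp constant comes from the fact that, by Lemma~\ref{lem:local}, almost every complex can serve as the variable part.

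We need two further results. First, Rattaggi~\cite{Rat07} constructed an $(m_0,n_0)$-complex $Y$, for some $m_0,n_0\ge2$, such that $\Gamma_Y^+$ is simple. Second, we need the following rigidity theorem of Burger, Mozes and Zimmer~\cite[Theorem~1.4.1]{BMZ09}, in the form used in~\cite{LLM23}.

\begin{thm}\label{thm:rigid}
Every isomorphism between two irreducible cocompact lattices in $\Aut(T_{2m})\times\Aut(T_{2n})$ with primitive local actions is induced by an automorphism of $T_{2m}\times T_{2n}$.
\end{thm}

Partition the generators as
\[
A^+=A_0\cup A_1\cup\{s_1,s_2\},\qquad B^+=B_0\cup B_1\cup\{t_1,t_2\},
\]
where $|A_0|=m_0$ and $|B_0|=n_0$. For $i=1,2$, fix a cyclic permutation $\pi_i$ of $B^+\setminus\{t_{3-i}\}$ which sends some element of $B_0$ into $B_0$. Similarly, fix a cyclic permutation $\rho_i$ of $A^+\setminus\{s_i\}$ which sends some element of $A_0$ into $A_0$.

Given a complex $X$ on the generators $A_1\cup B_1$, let $\widehat X$ consist of the following squares:
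\begin{itemize}
\item the squares of $X$, and the squares of $Y$ written in the generators $A_0\cup B_0$;
\item the commutators $aba^{-1}b^{-1}$, for $(a,b)\in(A_0\times B_1)\cup(A_1\times B_0)$;
\item the squares $s_ibs_i^{-1}\pi_i(b)^{-1}$, for $i=1,2$ and $b\in B^+\setminus\{t_{3-i}\}$;
\item the squares $\rho_i(a)t_ia^{-1}t_i^{-1}$, for $i=1,2$ and $a\in A^+\setminus\{s_i\}$.
\end{itemize}
The squares of the third kind cover each corner formed from $s_i$ and a generator other than $t_{3-i}$ exactly once. Those of the fourth kind do the same for $t_i$ and the generators other than $s_i$. So $\widehat X$ is an $(m,n)$-complex, and it clearly determines $X$.

\begin{lem}\label{lem:hat}
Suppose that $m,n$ are sufficiently large, and that both local groups of $X$ contain the alternating group. Then the same is true of $\widehat X$, and $\Gamma_{\widehat X}^+$ is simple.
\end{lem}

\begin{proof}
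Let $C\subseteq B$ be the set of letters corresponding to $B_1$. For $a\in A_1$, the permutation $\sigma_a$ of $\widehat X$ acts on $C$ as it does in $X$, and fixes all other letters. So $P_B$ contains $\Alt(C)$. Moreover, $\sigma_{s_i}$ sends $b^{\pm1}$ to $\pi_i(b)^{\pm1}$ for $b\ne t_{3-i}$. Hence the translates of $C$ under $P_B$ cover $B$. Since $|C|>|B|/2$, each translate meets $C$. Alternating groups on two intersecting sets of size at least three generate the alternating group on their union, so $P_B\ge\Alt(B)$. The argument for $P_A$ is the same.

By Theorem~\ref{thm:criterion}, the group $\Gamma=\Gamma_{\widehat X}$ is irreducible and hereditarily just-infinite. Consider any finite quotient of $\Gamma$. The infinite simple group $\Gamma_Y^+$ has trivial image in it. So all generators in $B_0$ have the same image, whose square is trivial. In particular, for each $i$, some $b\in B_0$ has the same image as $\pi_i(b)$. Conjugating repeatedly by $s_i$ shows that all generators in the cycle $\pi_i$ have this image. Thus all letters of $B$ have a common image of order at most two. The same holds for $A$, and the two images commute.

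It follows that every finite quotient of $\Gamma$ kills $\Gamma^+$. So $\Gamma^+$ has no proper subgroup of finite index. As it is just-infinite, it is simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Lemma~\ref{lem:local} and~\eqref{eq:N}, the number of complexes $\widehat X$ to which Lemma~\ref{lem:hat} applies is
\[
(1-o(1))N(m-m_0-2,\,n-n_0-2)=\left(4mn/e^3\right)^{mn}e^{o(mn)}.
\]
It remains to show that only $e^{o(mn)}$ of them can give groups in the same commensurability class.

Suppose that two of these groups, $\Gamma_1$ and $\Gamma_2$, are commensurable. Each $\Gamma_i^+$ is contained in every finite-index subgroup of $\Gamma_i$, so $\Gamma_1^+\cong\Gamma_2^+$. The local actions of $\Gamma_i^+$ have index at most two in those of $\Gamma_i$. They therefore contain the alternating groups, and are primitive. By Theorem~\ref{thm:rigid}, the quotients $\Gamma_i^+\backslash(T_{2m}\times T_{2n})$ are isomorphic square complexes.

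Such a quotient has four vertices, $4m$ horizontal edges and $4n$ vertical edges. We can read off $\widehat X$ from it once we know which edges are horizontal, which vertex is the base vertex, and how the edges are labelled by letters. There are at most $8\,((2m)!\,(2n)!)^2=e^{o(mn)}$ ways to make these choices.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

The main open problem is Conjecture~\ref{conj:simple}. By Theorem~\ref{thm:main}, it would suffice to show that $\Gamma_{\bX}$ is a.a.s.\ not residually finite. Our union bound says nothing about quotients of order much larger than $e^{\mu}$. One might instead look for a fixed subcomplex, such as $Y$, whose group is not residually finite. Heuristically this should fail: for $m=n$, one expects about $n^{m_0+n_0-2m_0n_0}$ copies of a given $(m_0,n_0)$-complex, and this tends to zero when $m_0,n_0\ge2$.

A second question is whether $\bX$ a.a.s.\ contains an anti-torus, as suggested by~\cite{Pre18}. It is open whether every irreducible lattice in a product of two trees has one (see~\cite{CV26}). By Lemma~\ref{lem:local}, it would be enough to prove this for lattices whose local groups contain the alternating groups.

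Finally, it would be interesting to remove the condition $\log(m+n)=o(\mu)$, and in particular to understand the case where $m$ is fixed and $n\to\infty$. Both our union bounds and the irreducibility criterion use this condition.

\end{document}
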